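# The Kawaguchi–Silverman conjecture for Calabi–Yau threefolds and for varieties of large irregularity

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

All varieties and maps are defined over $\overline{\mathbb Q}$. Let $f$ be a dominant rational self-map of a projective variety $X$ of dimension $d$, with first dynamical degree $\delta_f$. We say that **KSC holds for $f$** if every point $x$ with a well-defined Zariski dense orbit satisfies
$$\alpha_f(x):=\lim_{n\to\infty}h_H(f^n(x))^{1/n}=\delta_f,$$
where $h_H\ge1$ is an ample height.

**Known results.** Chen, Lin and Oguiso [CLO, Theorems 1.5 and 1.6] proved KSC on a smooth $X$ in the following cases:

- birational maps when $\kappa(X)=0$ and $q(X)\ge d-1$;
- dominant rational maps when $\kappa(X)=0$ and $q(X)=d$;
- automorphisms of irregular threefolds;
- birational maps of irregular threefolds not covered by rational surfaces.

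S. Li [Li] proved KSC for automorphisms when $q(X)\ge d-1$, and Xie [Xie] proved it for birational maps of surfaces. The work of Matsuzawa and Wang [MW] covers threefold automorphisms with $\delta_f>\delta_{f^{-1}}$. Lesieutre and Satriano [LS] proved KSC for hyperkähler manifolds and reduced the case of automorphisms with $K_X\equiv0$ to strict Calabi–Yau manifolds. The first such case, Calabi–Yau threefolds, is left open in [LS] and [Li].

**New results.** We settle that case and extend both theorems of [CLO].

**Theorem A.** *Let $X$ be a normal projective threefold with an effective $\mathbb Q$-divisor $\Delta$ such that $(X,\Delta)$ is klt and $K_X+\Delta\sim_{\mathbb Q}0$. Then KSC holds for every automorphism of $X$. In particular, it holds for all automorphisms of Calabi–Yau threefolds.*

**Theorem B.** *Let $X$ be a smooth projective variety of dimension $d$. KSC holds for $f$ in each of the following cases.*

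- *(a) $q(X)\ge d-2$ and $f$ is an automorphism.*
- *(b) $q(X)\ge d-2$ and $f$ is birational, unless the Albanese map is surjective with general fibre a rational surface. There is no exception if $\kappa(X)\ge0$.*
- *(c) $q(X)\ge d-1$, $\kappa(X)\ge0$, and $f$ is any dominant rational map.*
- *(d) $q(X)\ge d-3$, $K_X\equiv0$, and $f$ is a surjective endomorphism. Instead of the bound on $q(X)$, it suffices that the Beauville–Bogomolov decomposition has no strict Calabi–Yau factor of dimension $\ge4$.*

We do not resolve the exception in (b), which for $d=3$ is the case left open in [CLO].

The main difficulty in Theorem A is the case $\delta_f=\delta_{f^{-1}}$. There one has a nef class of numerical dimension two, and constructing a fibration from it is a problem of abundance type. We avoid that problem. We show that a counterexample would have linear height growth, and exclude it by a $p$-adic transcendence argument. The auxiliary functions are sections of stable vector bundles of very small slope.

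## 2. Preliminaries

We write $x_n=f^n(x)$. A sequence is *generic* if every proper closed subset contains only finitely many of its terms. Geometric results stated over $\mathbb C$ are used over $\overline{\mathbb Q}$ by base change.

**(F1)** One always has $\limsup h_H(x_n)^{1/n}\le\delta_f$ [Ma]. For surjective endomorphisms the limit exists [KS], and KSC is unaffected by passing to an iterate or along an equivariant generically finite morphism [MZ, Lemma 2.5].

**(F2)** A dense orbit of an étale endomorphism is generic [BGT].

**(F3)** KSC holds for:

- surjective self-morphisms of abelian varieties [Si], and of their finite quotients étale in codimension one [MZ, Theorem 2.8];
- automorphisms of hyperkähler manifolds, including K3 surfaces [LS];
- birational self-maps of surfaces [Xie].

**(F4)** If $f$ covers $g$, the $k$-th dynamical degree of $f$ is the maximum, over $i+j=k$, of the $i$-th degree of $g$ times the $j$-th relative degree [DN]. In particular, $\delta_f=\delta_g$ if $f$ is birational and the relative dimension is at most one.

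**(F5)** (Hodge index theorem.) For a nef class $N$ on a smooth projective threefold, the *$N$-form* $(u,v)\mapsto u\cdot v\cdot N$ has at most one positive direction. So if $u,v$ are isotropic and orthogonal, then $u\cdot N$ and $v\cdot N$ are linearly dependent. If $N$ is ample, the form is nondegenerate.

**(F6)** (Siegel's lemma [BG, §2.9].) Consider a homogeneous linear system over a number field $K$, of rank $R$ in $n$ unknowns, in which each equation has logarithmic projective height at most $B$. Its solution space has a basis whose heights sum to at most $R(B+\log n)+C_K(n-R)$. A vector of height $h$ can be scaled to have integral coordinates bounded by $C_Ke^h$ at all infinite places.

We also use Fujita's vanishing theorem and Siu's criterion: on a threefold, a difference $P-Q$ of nef classes is big if $P^3>3P^2Q$ [Laz, 1.4.35 and 2.2.15].

**Lemma 2.1.** *Let $\pi:X\dashrightarrow Y$ be dominant, with $\pi f=g\pi$ and $\delta_f=\delta_g$. Suppose KSC holds for $g$. Then it holds for $f$ in each of these cases:*

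1. *$\pi$ and $g$ are morphisms;*
2. *$f$ is an automorphism;*
3. *$\pi$ is birational and $g$ is an étale endomorphism.*

*Proof.* Ample heights satisfy $h_Y\circ\pi\le Ch_X$ on a dense open set $U$, and on all of $X$ if $\pi$ is a morphism. By (F1), it suffices to show that a tail of any dense orbit lies in $U$ and maps to a well-defined $g$-orbit. This is clear in case 1, and follows from (F2) in case 2.

In case 3, shrink $U$ so that $\pi:U\to V$ is an isomorphism, and move along the orbit so that $x\in U$. Put $y_n=g^n(\pi(x))$. If $x_n\in U$, then $\pi(x_n)=y_n$, since $\pi f^n$ and $g^n\pi$ agree near $x$. Thus $(y_n)$ is dense, and by (F2) it lies in $V$ for large $n$. For such $n$, the maps $f^n$ and $\pi^{-1}g^n\pi$ agree near $x$, so $x_n\in U$. ∎

## 3. The shape of a counterexample in dimension three

In Sections 3 and 4 we assume:

> $X$ is a smooth projective threefold with $q(X)=0$, $f\in\operatorname{Aut}(X)$, and $x$ has a dense orbit with $\alpha_f(x)<\lambda:=\delta_f$.

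Then $\operatorname{Pic}(X)$ is finitely generated and $\operatorname{Pic}(X)_{\mathbb R}=N^1(X)_{\mathbb R}$. Put $\lambda'=\delta_{f^{-1}}$. Both $\lambda$ and $\lambda'$ exceed $1$. By Perron–Frobenius, there are nonzero nef classes with
$$f^*\theta^+=\lambda\theta^+,\qquad f^*\theta^-=\lambda'^{-1}\theta^-.$$
Set
$$A=\theta^++\theta^-,\qquad \deg D=D\cdot A^2,\qquad \mu=\lambda'/\lambda.$$

The Hodge index arguments below are in the style of [DS] and [LB]. Part 2 is related to the main theorem of [SXY].

**Proposition 3.1.**

1. *We have $h_A(x_n)=O(1)$, $(\theta^\pm)^2\equiv0$, $A^3=0$ and $A^2\not\equiv0$. Moreover, $\deg f^*D=\mu\deg D$.*
2. *There is a sequence $h_n\to\infty$ with $h_D(x_n)=(\deg D+o(1))h_n$ for every $D$. Also $1\le\mu<\lambda$.*
3. *The eigenvalues $\lambda$ and $1/\lambda'$ of $f^*$ are simple and are the only ones of their modulus. No positive real eigenvalue has a nontrivial Jordan block.*
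4. *If $\mu=1$, then $h_n=O(n)$.*

*Proof.* (1) Tate's limit argument gives $h_{\theta^+}(x_n)=\lambda^n\hat h(x)+O(1)$, and $\hat h(x)=0$ because $\alpha_f(x)<\lambda$. The recursion $h_{\theta^-}(x_{n+1})=\lambda'^{-1}h_{\theta^-}(x_n)+O(1)$ shows that $h_{\theta^-}(x_n)$ is bounded too.

By (F2) and Northcott's theorem, the height of a big class tends to infinity along the orbit. So $A$ is not big, and all triple products of $\theta^+,\theta^-$ vanish.

By (F5) for an ample class, $\theta^+\theta^-\not\equiv0$. By (F5) for the $\theta^+$-form, $(\theta^+)^2$ and $\theta^+\theta^-$ are dependent. They have different eigenvalues, so $(\theta^+)^2\equiv0$. Likewise $(\theta^-)^2\equiv0$. Hence $A^2=2\theta^+\theta^-$, which gives the formula for $\deg f^*D$.

(2) Suppose $\deg D>0$, and write $D=H_1-H_2$ with $H_i$ ample. Then
$$(H_1+tA)^3-3(H_1+tA)^2H_2=3t^2\deg D+O(t).$$
Therefore
$$\deg D>0\ \Longrightarrow\ D+tA\text{ is big for }t\gg0.\tag{3.1}$$
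By (1), $h_D(x_n)$ is then bounded below.

Fix an ample $H$ and put $h_n=h_H(x_n)/\deg H$. For arbitrary $D$, apply this lower bound to $\varepsilon H\pm\big(D-\frac{\deg D}{\deg H}H\big)$ to get the asymptotic formula. Taking $D=f^*H$ gives $h_{n+1}/h_n\to\mu$. Thus $\mu=\alpha_f(x)\in[1,\lambda)$.

(3) The eigenvalues of $f^*$ on curve classes have modulus in $[1/\lambda,\lambda']$. By (2), $\lambda^2>\lambda'$ and $\lambda'^{-2}<1/\lambda$. So the real subspace belonging to the eigenvalues of modulus $\lambda$ is totally isotropic for the $H$-form, and hence is a line. The same holds for modulus $1/\lambda'$.

Let $w$ be a real eigenvector with $\deg w=0$ and eigenvalue different from $\lambda$ and $1/\lambda'$. We claim that $w^2\not\equiv0$. Otherwise (F5) makes $w\theta^+$ and $\theta^-\theta^+$ dependent, and comparing eigenvalues gives $w\theta^+\equiv0$. Then (F5) for the $H$-form makes $w$ proportional to $\theta^+$, a contradiction.

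Let $k+1$ be the largest size of a Jordan block with positive eigenvalue, attained at $\rho$, and suppose $k\ge1$. Choose $v$ in this block such that $n^{-k}\rho^{-n}f^{n*}v$ tends to an eigenvector $w$. Since $w$ lies in both the kernel and the image of $f^*-\rho$, part (1) gives $\deg w=0$. Thus $w^2\not\equiv0$, and $f^{n*}(v^2)$ grows like $n^{2k}\rho^{2n}$. By duality, $f^*$ has a Jordan block of size at least $2k+1$ on $N^1(X)_{\mathbb R}$, with eigenvalue $\rho^{-2}$. This contradicts maximality.

(4) By (3), the component $\theta^0$ of $H$ for the eigenvalue $1$ is invariant. So $h_{\theta^0}(x_{n+1})=h_{\theta^0}(x_n)+O(1)$. Since $\deg\theta^0=\deg H>0$, part (2) gives $h_n=O(n)$. ∎

## 4. The transcendence argument

**Theorem 4.1.** *In the setting of Section 3, if $\mu=1$ then $\deg K_X>0$.*

Throughout this section we suppose, for a contradiction, that $\mu=1$ and $\deg K_X\le0$.

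### 4.1. Setup and a $p$-adic estimate

Choose a torsion-free, $f^*$-stable subgroup $\Lambda\subset\operatorname{Pic}(X)$ of finite index, with a basis of very ample line bundles $L_j$. A suitable multiple of $\operatorname{Pic}(X)$ will do. We write line bundles additively. Let $|\cdot|$ be the maximum norm in this basis, and put $H=\sum L_j$. By Proposition 3.1(3), we may rescale $\theta^\pm$ so that
$$\theta^\pm=\lim_{m\to\infty}\lambda^{-m}(f^{\pm m})^*H.$$

Let $K$ be a number field of definition. Choose a normal projective model $\mathcal X/\mathcal O_K$ on which the $L_j$ extend, and smooth hermitian metrics at infinity. This gives norms $\|\cdot\|_v$ on each $M\in\Lambda$, and heights $h_M$ linear in $M$.

We write $\sum'_v$ for the sum over places with weights $[K_v:\mathbb Q_v]/[K:\mathbb Q]$. When we enlarge $K$, we normalize the base change of $\mathcal X$; the norms do not change.

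Each vector bundle $\mathcal E$ will be embedded as a subbundle of some $(aH)^{\oplus b}$ and given the maximum norms. A section of $\mathcal E\otimes M$ has **size at most $B$** if its sup norm is at most $1$ at all finite places and at most $e^B$ at all infinite places.

The next lemma uses finite differences as in Poonen [Po].

**Lemma 4.2.** *After replacing $f$ by an iterate, there is $c>0$ with the following property. Let $s$ be a section of size at most $B$ of any $\mathcal E\otimes M$, over any finite extension of $K$. If $s$ vanishes at $x_0,\dots,x_{n-1}$, then*
$$\sum\nolimits'_v\log\|s(x_n)\|_v\le B-cn.$$

*Proof.* Choose a prime $\mathfrak p$, with uniformizer $\varpi$, over which $\mathcal X$ is smooth and $f$ extends to an automorphism. Let $(R,\mathfrak m)$ be the local ring of $\mathcal X$ at the reduction of $x$. After iterating, $f$ fixes this point and acts trivially on the finite ring $R/\mathfrak m^2$.

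The operator $\nabla=f^*-1$ satisfies $\nabla R\subset\mathfrak m^2$ and $\nabla(uv)=\nabla(u)f^*v+u\nabla(v)$. Hence $\nabla\mathfrak m^k\subset\mathfrak m^{k+1}$, and so $\nabla^nR\subset\mathfrak m^n$.

Suppose $s$ is defined over $K'$. In a local frame, each coordinate $u$ of $s$ lies in $R\otimes_{\mathcal O_K}\mathcal O_{K'}$. The vanishing hypothesis gives $u(x_n)=(\nabla^nu)(x)$, which is divisible by $\varpi^n$. Take $c=-\sum'_{v\mid\mathfrak p}\log|\varpi|_v$, which is independent of $K'$. ∎

We make this replacement and fix $c$.

### 4.2. Divisors of degree zero

Call a prime divisor *null* if it has degree zero. We first note:
$$\text{if }w\ne0\text{ is }f^*\text{-periodic and }\deg w=0,\text{ then }wA\equiv0\text{ and }w^2H<0.\tag{4.1}$$
Indeed, $w^2\theta^+=0$ by invariance. So (F5) makes $w\theta^+$ and $\theta^-\theta^+$ dependent, and comparing eigenvalues gives $w\theta^+\equiv0$. Likewise $w\theta^-\equiv0$. Since $A^2H>0$, the Hodge index theorem gives $w^2H<0$.

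**Lemma 4.3.** *There are only finitely many null divisors.*

*Proof.* Suppose not. As $\operatorname{Pic}(X)$ is finitely generated, there are nonconstant rational functions all of whose zeros and poles are null. Let $\mathbb F$ be the algebraic closure in $\overline{\mathbb Q}(X)$ of the field they generate. It is $f^*$-stable. Its transcendence degree is not $3$, because big divisors have positive degree.

If the transcendence degree is $1$, then $\mathbb F=\overline{\mathbb Q}(z)$, since $q(X)=0$. The pencil defined by $z$ has an invariant class $w\neq0$ with $\deg w=0$ and $w^2H\ge0$. This contradicts (4.1).

If it is $2$, then $f$ covers a birational map of a surface. KSC then holds for $f$ by (F3), (F4) and Lemma 2.1(2), contrary to our assumption. ∎

### 4.3. Semistable bundles of small slope

Call a sequence $(M_t)_{t\ge1}$ in $\Lambda$ *admissible* if $M_t-tA$ is bounded. For every $\varepsilon>0$ there is an admissible sequence with $0\le\deg M_t\le\varepsilon$:

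- If $\deg\operatorname{Pic}(X)$ is discrete, then $\{\deg=0\}$ is a rational hyperplane containing $A$, and we can take $\deg M_t=0$.
- Otherwise $\deg\Lambda$ is dense in $\mathbb R$. Any admissible sequence has bounded degrees, so it can be corrected using finitely many elements of $\Lambda$.

**Lemma 4.4.** *If $\mathcal F$ is torsion-free of rank $r$ and $(M_t)$ is admissible, then*
$$h^0(\mathcal F\otimes M_t)-h^1(\mathcal F\otimes M_t)=\frac{t^2}{2}\Big(\deg\mathcal F+r\deg M_t-\frac r2\deg K_X\Big)+O(t).$$

*Proof.* Since $A^3=0$, Riemann–Roch gives this formula for $\chi(\mathcal F\otimes M_t)$. It remains to bound $h^2$ and $h^3$.

Adding a fixed ample class makes all $M_t$ nef. By Fujita vanishing, there is a very ample $S$ such that $\mathcal F(kS)\otimes M_t$ has no higher cohomology for $k=1,2$ and all $t$. Let $\Gamma$ be the intersection of two general members of $|S|$. The Koszul complex gives, for $i=2,3$,
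$$h^i(\mathcal F\otimes M_t)\le h^{i-2}\big(\Gamma,(\mathcal F(2S)\otimes M_t)|_\Gamma\big)=O(t).\qquad∎$$

Slopes $\operatorname{sl}=\deg/\operatorname{rank}$ and stability refer to the movable curve class $A^2$. Tensor products, and hence symmetric powers, of semistable bundles are semistable [GKP1, Theorem 4.2]. The next construction imitates Atiyah's bundles of degree one on an elliptic curve [At].

**Lemma 4.5.** *For every $\varepsilon>0$ there is a semistable vector bundle $\mathcal E$ with $\frac12\deg K_X<\operatorname{sl}(\mathcal E)\le\varepsilon$.*

*Proof.* If $\deg K_X<0$, take $\mathcal O_X$. If $\deg\operatorname{Pic}(X)$ is dense, take a line bundle. So assume $\deg K_X=0$ and $\deg\operatorname{Pic}(X)=\nu\mathbb Z$ with $\nu>0$. It suffices to construct, for each $r$, a stable bundle $\mathcal E_r$ of rank $r$ and degree $\nu$.

Start with a line bundle. Given $\mathcal E_r$, choose an admissible sequence of degree zero and put $\mathcal G_t=\mathcal E_r^\vee\otimes M_t$. By Lemma 4.4, $h^1(\mathcal G_t)\to\infty$. Let $D_i$ be the null divisors and $U=X\setminus\bigcup D_i$.

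*Claim: the kernel of $H^1(X,\mathcal G_t)\to H^1(U,\mathcal G_t)$ has bounded dimension.*

The $D_i$ are permuted by $f$, so (4.1) applies to their span. They are linearly independent in $N^1(X)_{\mathbb R}$. Indeed, a relation $P\equiv Q$ between effective combinations without common components gives $P^2H\ge0$, so $P=Q=0$. Hence the matrix $(D_iD_jH)$ is negative definite. Also, the numbers $M_tD_iH$ are bounded, since $AD_i\equiv0$.

Embed $\mathcal E_r^\vee$ as a subbundle of $(aH)^{\oplus b}$. By negative definiteness, there is $m_0$ with the following property. If $D=\sum m_iD_i$ is effective and $\max m_i>m_0$, then some $i$ with $m_i>0$ satisfies
$$(aH+M_t+D)\cdot D_i\cdot H<0\quad\text{for all }t.$$
For this $i$ we have $H^0(D_i,\mathcal G_t(D)|_{D_i})=0$, so $H^1(\mathcal G_t(D-D_i))\to H^1(\mathcal G_t(D))$ is injective.

Now $H^1(U,\mathcal G_t)=\varinjlim_DH^1(X,\mathcal G_t(D))$. So a class that dies on $U$ already dies in $H^1(\mathcal G_t(D_0))$, where $D_0=m_0\sum D_i$. The kernel therefore has dimension at most $h^0(\mathcal G_t(D_0)|_{D_0})$.

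This last sheaf has a filtration of fixed length whose quotients embed in sums of $b$ line bundles of bounded $H$-degree on the $D_i$. Such line bundles have boundedly many sections. This proves the claim.

For large $t$, there is thus an extension
$$0\to M_t\to\mathcal E_{r+1}\to\mathcal E_r\to0$$
that does not split over $U$.

Suppose $\mathcal F\subset\mathcal E_{r+1}$ has rank at most $r$ and positive degree. Since $\deg(\mathcal F\cap M_t)\le0$, its image $\mathcal F'\subset\mathcal E_r$ has degree at least $\nu$. Stability of $\mathcal E_r$ forces $\mathcal F'$ to have rank $r$. Hence $\mathcal F\cong\mathcal F'$ and $\deg\mathcal F'=\nu$.

It follows that $\mathcal E_r/\mathcal F'$ is supported on null divisors and a set of codimension at least two. The extension then splits on $U$ outside that set, and hence on $U$. This contradiction shows that $\mathcal E_{r+1}$ is stable. ∎

For a nonzero vector $\xi$ in a fibre of $\mathcal E$, put $\operatorname{ht}(\xi)=\sum'_v\log\|\xi\|_v$. This is a Weil height for $\mathcal O(1)$ on the bundle $\mathbb P(\mathcal E)$ of lines in $\mathcal E$.

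**Lemma 4.6** (Liouville inequality). *Let $\mathcal E$ be semistable and let $\varepsilon>0$. For all large $n$, every nonzero $\xi\in\mathcal E(x_n)$ satisfies*
$$\operatorname{ht}(\xi)\ge-(\operatorname{sl}(\mathcal E)+\varepsilon)h_n.$$

*Proof.* Suppose lines $y_n\subset\mathcal E(x_n)$ violate the inequality for infinitely many $n$. Pass to a subsequence that is generic in an irreducible closed set $Y\subset\mathbb P(\mathcal E)$. The projection $p:Y\to X$ is surjective by (F2).

For $k\ge1$, let $\mathcal F_k$ be the image of $\operatorname{Sym}^k\mathcal E^\vee\to p_*\mathcal O_Y(k)$. It is a nonzero torsion-free quotient of a semistable bundle, so $\operatorname{sl}(\mathcal F_k)\ge-k\operatorname{sl}(\mathcal E)$.

Choose an integer $j$ with $0<j\deg H-k\operatorname{sl}(\mathcal E)\le\deg H$, and an admissible sequence with $0\le\deg M_t\le1$. By Lemma 4.4, $\mathcal F_k\otimes(jH+M_t)$ has a nonzero section for some $t$. Hence so does $\mathcal O_Y(k)\otimes p^*(jH+M_t)$.

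The height of this line bundle is bounded below along $(y_n)$. By Proposition 3.1(2),
$$k\operatorname{ht}(y_n)+\big(k\operatorname{sl}(\mathcal E)+\deg H+1+o(1)\big)h_n\ge-O(1).$$
This is a contradiction when $k\varepsilon>\deg H+1$. ∎

### 4.4. Sections of small size

**Lemma 4.7.** *Let $\mathcal E$ be a vector bundle and $(M_t)$ an admissible sequence with $h^0(\mathcal E\otimes M_t)\ge c_0t^2$ for large $t$, where $c_0>0$. After a fixed extension of $K$, the following holds. For every $\eta>0$ and all large $t$, there are at least $c_0t^2/2$ linearly independent sections of $\mathcal E\otimes M_t$ over $K$ of size at most $\eta t^2$.*

*Proof.* Write $\mathcal E$ as the kernel of a map $(aH)^{\oplus b}\to(a'H)^{\oplus b'}$. Choose sections $\sigma_j$ of $L_j$ with distinct smooth irreducible zero divisors $Y_j$. On each $Y_j$, fix a point, local frames of the $L_i$, and algebraic local coordinates in which $Y_j$ is a coordinate hyperplane. Enlarge $K$ to define these data.

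Let $0<\tau<1$. Below, $C$ denotes constants independent of $\tau$, $m$ and $t$, and $t$ is large in terms of $\tau$.

*Step 1: an ambient space with a small basis.* Fix isomorphisms of the $(f^{\pm1})^*L_j$ with the corresponding elements of $\Lambda$. They distort the norms by bounded factors, and are isometries at almost all places. So if a section $s$ of $M$ has size at most $B$, a nonzero integer multiple of $(f^{\pm1})^*s$ has size at most $B+C|M|$. Since $|(f^{\pm i})^*H|\le C\lambda^i$, each space $H^0((f^{\pm m})^*H)$ has a basis of size at most $C\lambda^m$.

Put $G_m=(f^m)^*H+(f^{-m})^*H$. Choose $m$ with $|\lambda^{-m}G_m-A|<\tau$, and set
$$Q_t=\lfloor t/\lambda^m\rfloor G_m+\lceil2\tau t\rceil H.$$
This class has three properties.

- $Q_t-M_t-aH=\sum e_jL_j$ with $0\le e_j\le4t$.
- $h^0(Q_t)\le C\tau t^3$. This follows from Fujita vanishing and Riemann–Roch, because $A^3=0$ and $|Q_t/t-A|\le4\tau$.
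- $H^0(Q_t)$ has a basis of size at most $Ct$. To see this, embed $X$ in a product of three projective spaces by $(f^m)^*H$, $(f^{-m})^*H$ and $H$. Fujita vanishing for the ideal sheaf shows that monomials in our three bases span $H^0(Q_t)$.

*Step 2: linear equations.* Put $\sigma=\prod\sigma_j^{e_j}$. Multiplication by $\sigma$ identifies $H^0(\mathcal E\otimes M_t)$ with a subspace $V\subset H^0(Q_t)^{\oplus b}$. It consists of the tuples that vanish to order $e_j$ along each $Y_j$ and satisfy the equations of $\mathcal E$.

A nonzero section of $M\in\Lambda$, on $X$ or on $Y_j$, has multiplicity at most $C|M|$ at any point. So $V$ is defined by the vanishing of certain Taylor coefficients of order at most $Ct$ at the fixed points. These are coefficients of the tuple and of its image under the map defining $\mathcal E$.

Apply Cauchy's inequalities at all places, on fixed polydiscs that have radius one at almost all places. They show that each equation has height at most $Ct$ in the basis of Step 1. The system has rank at most $C\tau t^3$.

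By (F6), $V$ has a basis whose heights sum to at most $C\tau t^4$. Heights are nonnegative and $\dim V\ge c_0t^2$. So at least half of these vectors have height at most $C\tau t^2$. After scaling, they give elements $u\in V$ of size at most $C\tau t^2+Ct$.

*Step 3: division by $\sigma$.* On $\mathcal X$, the section $u/\sigma$ has poles of order at most $Ct$ along a fixed finite set of vertical divisors. A positive integer at most $e^{Ct}$ clears them.

At an infinite place, $\|u/\sigma\|\le e^{Ct}\sup\|u\|$ on a fixed ball disjoint from the $Y_j$. For each coordinate $s$ of $u/\sigma$, the function $t^{-1}\log\|s\|$ is $C\omega$-plurisubharmonic, where $\omega$ is a fixed Kähler form. Compactness of sup-normalized $C\omega$-plurisubharmonic functions gives $\sup_X\|s\|\le e^{Ct}\sup_{\rm ball}\|s\|$.

Thus a multiple of $u/\sigma$ has size at most $C\tau t^2+Ct$. Taking $\tau$ small proves the lemma. ∎

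### 4.5. Proof of Theorem 4.1

By Proposition 3.1(4), $h_n\le C_0n$ for $n\ge1$. Put $\varepsilon=c/(8C_0)$. Choose $\mathcal E\subset(aH)^{\oplus b}$ by Lemma 4.5, and an admissible sequence with $0\le\deg M_t\le\varepsilon$. Lemma 4.4 gives $h^0(\mathcal E\otimes M_t)\ge c_0t^2$ for some $c_0>0$ and all large $t$.

Write $h_{M_t}=t\,h_A+h_{M_t-tA}$. Proposition 3.1 gives, uniformly in $t$,
$$h_{M_t}(x_n)\le(\varepsilon+o(1))h_n+Ct.$$
Combine this with Lemma 4.6. There is $n_0$ such that, for $n\ge n_0$ and all $t$, every section $s$ of $\mathcal E\otimes M_t$ with $s(x_n)\ne0$ satisfies
$$\sum\nolimits'_v\log\|s(x_n)\|_v\ge-4\varepsilon h_n-Ct\ge-\frac c2n-Ct.\tag{4.2}$$

Let $\beta,\eta>0$ be small and put $N=\lceil\beta t^2\rceil$. We seek a combination of the sections from Lemma 4.7 that vanishes at $x_0,\dots,x_{N-1}$. There are at least $c_0t^2/2$ unknowns and at most $bN$ equations. Each equation has height at most
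$$\eta t^2+\max_{n<N}h_{M_t+aH}(x_n)\le\eta t^2+C(N+t).$$

By (F6), there is a nonzero solution $s$ of size at most $2\eta t^2+C_1\beta N+O(t)$, with $C_1$ independent of $\beta$ and $\eta$. Choose $\beta$ so small that $C_1\beta\le c/8$, and then $\eta=c\beta/16$. The size of $s$ is then at most $cN/4+O(t)$.

Since the orbit is dense, there is a least $n$ with $s(x_n)\ne0$, and $n\ge N$. Lemma 4.2 and (4.2) give
$$-\frac c2n-Ct\le\frac c4N+O(t)-cn.$$
Hence $n=O(t)$. This contradicts $n\ge\beta t^2$ for large $t$. ∎

## 5. Proof of Theorem A

Suppose KSC fails for $f$. Then it fails on an equivariant resolution $\widetilde X\to X$. By [CLO, Theorem 1.6(2)], $q(\widetilde X)=0$, so Section 3 applies to $\widetilde X$.

Dynamical degrees are birational invariants, so we may take $\theta^\pm$ to be pullbacks of nef classes on $X$. Then
$$\deg K_{\widetilde X}=K_X\cdot A^2=-\Delta\cdot A^2\le0.$$
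Theorem 4.1 gives $\mu>1$. We show that $X$ is then equivariantly birational to a torus quotient, adapting the strategy of D.-Q. Zhang [Zh].

*Step 1: a nef and big sum of eigenvectors.* After iterating $f$, assume that no ratio of distinct eigenvalues of $f^*$ is a root of unity. Let $H$ be ample on $X$, and let $\theta^0\in N^1(X)_{\mathbb R}$ be its component for the eigenvalue $\mu$. By Proposition 3.1, $f^*\theta^0=\mu\theta^0$ and $\deg\theta^0=\deg H>0$. By (3.1), the class
$$B_{s,t}=\theta^0+s\theta^++t\theta^-$$
is big for large $s,t$.

The augmented base loci of the $B_{s,t}$ decrease as $s$ and $t$ increase. So they equal a fixed closed set $Z\ne X$ for all $s,t\ge t_0$. Since $f^*B_{s,t}=\mu B_{\lambda s/\mu,\,t/(\lambda'\mu)}$, the set $Z$ is $f$-invariant.

Let $V$ be a positive-dimensional component of $Z$, with $f^k(V)=V$. We claim that $\theta^0|_V$ is nef. If $V$ is a curve, then $\theta^0\cdot V=0$ because $\mu\ne1$.

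If $V$ is a surface, take an equivariant resolution with induced automorphism $g$, and let $H'$ be the pullback of $H$. The pullback of $\theta^0$ is the $\mu^k$-component of $H'$. A surface automorphism has at most one eigenvalue outside the closed unit disc on $N^1$, counted with multiplicity. So this component is either zero or equal to $\lim\mu^{-kn}g^{n*}H'$. In both cases it is nef.

Thus $B_{t_0,t_0}$ is nonnegative on curves in $Z$, and it is positive on all other curves. So $B=B_{t_0+1,t_0+1}$ is nef and big. A curve is $B$-trivial exactly when it is trivial for each of $\theta^0,\theta^+,\theta^-$.

*Step 2: contraction.* By the basepoint-free theorem for real divisors [BCHM, Theorem 3.9.1], applied on a small $\mathbb Q$-factorialization, $B$ is semiample. Write $B=\varphi^*B_Y$, with $\varphi:X\to Y$ birational, $Y$ normal and $B_Y$ ample.

The set of contracted curves is $f$-invariant, so $f$ descends to $f_Y\in\operatorname{Aut}(Y)$. The three eigenvectors descend too, because $\varphi^*N^1(Y)_{\mathbb R}$ is $f^*$-stable and contains $B$. The pair $(Y,\varphi_*\Delta)$ is klt, and $K_Y+\varphi_*\Delta\sim_{\mathbb Q}0$.

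*Step 3: $Y$ is a torus quotient.* None of $\lambda,\mu,1/\lambda'$ equals $1$, and their product is $1$. So no product of two of them equals $1$. This has three consequences.

- Invariance of $K_Y$ gives $K_Y\cdot B_Y^2=0$. Hence $\varphi_*\Delta=0$ and $K_Y\sim_{\mathbb Q}0$.
- A periodic curve would have $B_Y$-degree zero, so there is none. Hence $Y$ has isolated singularities.
- The rational subspace $\operatorname{Im}(f_Y^*-1)$ contains $B_Y$, so it contains an ample Cartier class $H_Y$. Invariance of $c_2(\widetilde X)$ shows that it has degree zero on the pullback of $H_Y$.

A klt variety that is smooth in codimension two, has $K\equiv0$, and satisfies this vanishing of $c_2$ is a finite quotient of an abelian variety, étale in codimension one [GKP2], [LT]. By (F3), KSC holds for $f_Y$, and hence for $f$. This contradiction proves Theorem A. ∎

## 6. Proof of Theorem B

### 6.1. Part (d)

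Since $K_X\equiv0$, the map $f$ is étale. By [Be], a finite Galois étale cover of $X$, of degree $k$ say, is the product of an abelian variety and a variety $Y$. Here $Y$ is a product of simply connected Calabi–Yau and hyperkähler manifolds.

Consider the subgroup of $\pi_1(X(\mathbb C))$ generated by all $k$-th powers. It has finite index, lies in the fundamental group of this cover, and is preserved by every endomorphism. So $f$ lifts to a cover $T\times Y$ with $T$ abelian.

As $Y$ is simply connected and $\operatorname{Aut}(Y)$ is discrete, the lift is a product $f_T\times f_Y$ with $f_Y$ an automorphism. By uniqueness of the decomposition, an iterate of $f_Y$ is a product of automorphisms of the factors.

For a product map, both $\alpha$ and $\delta$ are the maxima over the factors. So (F1), (F3) and Theorem A give KSC when there is no Calabi–Yau factor of dimension at least $4$. This condition holds if $q(X)\ge d-3$, since then $\dim Y\le3$.

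### 6.2. Parts (b) and (c)

Assume that $q(X)\ge d-2$ and that $f$ has a dense orbit. Let $p:X\to T$ be the Albanese map, and let $g:T\to T$ be the induced morphism. By [CLO, Proposition 5.1], $p$ is surjective.

On a variety of positive Kodaira dimension, some iterate of any dominant self-map preserves a nonconstant rational function [NZ, Theorem A]. Hence $\kappa(X)\le0$, and the Stein factorization of $p$ has Kodaira dimension zero. The latter is an abelian variety by [Ka1], so $p$ has connected fibres. Let $F$ be a general fibre; then $\dim F\le2$.

If $\delta_f=\delta_g$, we are done by (F3) and Lemma 2.1(1).

*Suppose $\kappa(F)\ge0$.* This holds whenever $\kappa(X)\ge0$. Since $\dim F\le3$, the variety $X$ has a good minimal model $X'$ [Lai, Theorem 4.5], and $K_{X'}\sim_{\mathbb Q}0$. By [Ka2, Theorem 8.3], $X'\to T$ is an étale locally trivial fibre bundle. Its fibre $F'$ is terminal of dimension at most two, so $F'$ and $X'$ are smooth. Let $f'$ be the induced self-map of $X'$.

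If $\dim F\le1$, then $X'$ contains no rational curve, so $f'$ is a morphism.

If $\dim F=2$ and $f$ is birational, then $f'$ induces isomorphisms between general fibres. Étale locally on $T$, it is given by a rational map from a smooth variety to a component of $\operatorname{Aut}(F')$. That component is an abelian variety, possibly a point, so the map is regular. Again $f'$ is a morphism.

In both cases $f'$ is étale. Part (d) and Lemma 2.1(3) give KSC for $f$. This proves (c).

*Suppose $\kappa(F)=-\infty$ and $f$ is birational.* If $F$ is a curve, then $\delta_f=\delta_g$ by (F4). If $F$ is an irrational ruled surface, its unique ruling factors $p$ into two equivariant fibrations of relative dimension one. Again $\delta_f=\delta_g$. This proves (b).

### 6.3. Part (a)

It remains to treat an automorphism $f$ when $F$ is a rational surface and $\lambda:=\delta_f>\delta_g$. By (F3), we may assume $\dim T\ge1$. We construct an equivariant map to a surface. The use of the orbit of an exceptional divisor follows an idea of Lesieutre [Le].

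*Step 1: two isotropic classes.* By (F4), $\lambda$ is the spectral radius of $f^*$ on the image of $N^1(X)$ in $N^1(F)$. There $f^*$ is an isometry of a hyperbolic lattice, so $1/\lambda$ is a Galois conjugate of $\lambda$.

By (F4) and log-concavity, the second dynamical degree of $f$ is at most $\max(\delta_g^2,\lambda\delta_g)<\lambda^2$. So all products of vectors in the generalized $\lambda$-eigenspace vanish. By the Hodge index theorem, this eigenspace is a line. It is spanned by a nef class $\theta$ defined over $\mathbb Q(\lambda)$, with $\theta^2\equiv0$ and $\theta|_F\ne0$.

Let $\theta'$ be the Galois conjugate of $\theta$ with eigenvalue $1/\lambda$. Then $\theta'^2\equiv0$, and $\theta$ and $\theta'$ vanish on the same curves. For $H$ ample, $\theta'|_F$ is proportional to $\lim\lambda^{-n}(f^{-n})^*H|_F$. We choose its sign so that it is nef. Then $\theta\theta'F>0$. By invariance, $K_F$ is orthogonal to both restrictions.

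*Step 2: an exceptional divisor.* The set of critical values of $p$ is $g$-invariant. It contains no divisor. Indeed, an invariant divisor is pulled back from an ample divisor on a quotient of $T$, and $g$ would act on that quotient with finite order, contradicting density.

Work over $\mathbb C$ for the moment. Let $\Gamma\subset T$ be a very general complete intersection curve, with $\Gamma=T$ if $\dim T=1$. Then $X_\Gamma=p^{-1}(\Gamma)$ is smooth over $\Gamma$.

Run the minimal model program for $X_\Gamma$ over $\Gamma$. The fibres are irreducible, so no divisorial contraction sends a divisor to a point. By Mori's classification [Mo], each birational step is therefore the blow-down to a smooth curve in a smooth threefold, again with irreducible fibres.

As long as the contracted rays are $\theta$-trivial, both $\theta$ and $\theta'$ descend. Together with the canonical class, they remain linearly independent on the general fibre. But the final Mori fibre space has relative Picard number at most $2$ over $\Gamma$: its base is either $\Gamma$ or a ruled surface over $\Gamma$ with irreducible fibres.

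So there is a first birational step whose ray is not $\theta$-trivial. Its exceptional divisor $E'$ dominates $\Gamma$ and is a $\mathbb P^1$-bundle over a curve. On $E'$, the classes $\theta$ and $\theta'$ are isotropic and have positive degree on the ruling. Since $E'$ has Picard number two, they are proportional. Thus $\theta\theta'E'=0$.

The strict transform of $E'$ meets general fibres of $X_\Gamma$ in curves of negative self-intersection. Negative curves on the geometric generic fibre of $p$ are rigid. They sweep out countably many prime divisors of $X$, all defined over $\overline{\mathbb Q}$. By Bertini, each meets $X_\Gamma$ in an irreducible surface. Hence one of them, say $E$, cuts out the strict transform of $E'$.

*Step 3: the orbit of $E$.* We claim that $\zeta=p_*(\theta\theta'E)\in N^1(T)_{\mathbb R}$ is zero. Let $\Gamma'$ be a general translate of any curve in $T$. On a resolution of each component of $E\cap p^{-1}(\Gamma')$, the classes $\theta$ and $\theta'$ are isotropic and have positive degree on the fibres. By the Hodge index theorem, their product is nonnegative.

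So $\zeta$ is nef. Since $\zeta\cdot\Gamma=0$, it follows that $\zeta=0$. As $\theta\theta'$ is invariant, the divisors $E_n=f^n(E)$ satisfy
$$p_*(\theta\theta'E_n)=0\qquad(n\in\mathbb Z).\tag{6.1}$$
They are distinct, because $\theta E_nF=\lambda^n\,\theta EF$ and $\theta EF>0$.

*Step 4: the surface.* The $E_n$ are defined over one number field $K$, and $\operatorname{Pic}(X_K)$ is finitely generated. So there are nonconstant rational functions with zeros and poles among the $E_n$. They generate an $f^*$-stable field. Choose finitely many of them, $u_1,\dots,u_k$, that generate this field. We obtain a dominant map $\psi:X\dashrightarrow Y$ and an induced birational map $f_Y$.

Each $u_i$ is nonconstant on $F$. If $\psi(F)$ were a curve, $p$ would factor into two equivariant fibrations of relative dimension one, giving $\delta_f=\delta_g$. So $(\psi,p)$ is generically finite onto its image.

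Suppose $\dim Y\ge3$. At a general point, $dp$ maps $\ker d\psi$ injectively onto a proper subspace of the tangent space of $T$. Hence $\psi$ is generically finite on $X_\Gamma$ for general $\Gamma$.

The system spanned by $1,u_1,\dots,u_k$ then gives a big divisor $P$ on $X_\Gamma$ that moves without fixed components. Writing one factor $P$ at a time as an ample class plus an effective class gives $\theta P^2>0$.

On the other hand, $P$ is a combination of the $E_n|_{X_\Gamma}$. By (6.1), $\theta'$ is orthogonal to $P$ for the $\theta$-form on $X_\Gamma$. It is also isotropic, so by (F5) it lies in the kernel of that form. This contradicts $\theta\theta'F>0$.

Thus $\dim Y=2$, and $X\dashrightarrow Y\times T$ is dominant and generically finite. It follows that $\lambda=\max(\delta_{f_Y},\delta_g)$, so $\delta_{f_Y}=\lambda$. Xie's theorem in (F3) and Lemma 2.1(2) give KSC for $f$. ∎
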